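\documentclass[reqno,11pt]{amsart}
\usepackage[top=2.0cm,bottom=2.0cm,left=3cm,right=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\div{\operatorname{div}}
\def\la{\langle}
\def\ra{\rangle}
\def\jv{\langle v\rangle}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\cR{\mathcal{R}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cN{\mathcal{N}}
\def\cX{\mathcal{X}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\fm{\mathfrak{m}}
\def\bP{\mathbf{P}}

\begin{document}
\title[From VML to compressible ideal MHD]{From Vlasov-Maxwell-Landau system with Coulomb potential to compressible ideal magnetohydrodynamics}
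\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth solution of the full compressible ideal magnetohydrodynamic (MHD) equations on the three-dimensional torus, with positive density and temperature, is a limit of nonnegative solutions of the two-species Vlasov-Maxwell-Landau system with Coulomb potential. The Knudsen number, the Larmor radius, the Debye length and the inverse speed of light vanish together. The MHD solution may be arbitrarily large, the masses and charges are arbitrary, and the convergence holds with a rate on any compact interval of smoothness. If the magnetic field has no zeros, the Larmor radius may be much smaller than the mean free path. The kinetic initial data are well prepared.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vlasov-Maxwell-Landau system}
Consider a plasma of ions ($s=+$) and electrons ($s=-$), with masses $m_\pm>0$ and charges $q_+>0>q_-$. In dimensionless variables $(x,v)\in\T^3\times\R^3$, the number densities $F=[F_+,F_-]$ and the fields $(E,B)$ obey the Vlasov-Maxwell-Landau (VML) system
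\begin{equation}\label{VML}
\left\{\begin{aligned}
&\partial_tF_s+v\cdot\nabla_xF_s+\frac{q_s}{\delta m_s}(E+v\times B)\cdot\nabla_vF_s=\frac1\eps Q_s(F,F),\\
&\gamma^2\partial_tE-\nabla\times B=-J[F],\qquad \partial_tB+\nabla\times E=0,\\
&\gamma^2\div E=\varrho[F],\qquad \div B=0,
\end{aligned}\right.
\end{equation}
where
\[
\varrho[F]=\frac1\delta\sum_sq_s\int F_s\,dv,\qquad J[F]=\frac1\delta\sum_sq_s\int vF_s\,dv .
\]
The units are such that the magnetic and kinetic pressures are comparable. The numbers $\eps$ and $\delta$ are the mean free path and the Larmor radius, divided by the macroscopic length, and $\gamma$ is the thermal speed divided by the speed of light. The scaled Debye length is $\gamma\delta$. We write $\tau=\eps/\delta$ for the Hall parameter.

With the Coulomb kernel $\Phi(w)=|w|^{-3}(|w|^2\mathrm{Id}-w\otimes w)$, the collision operator is
\begin{equation}\label{Q}
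\begin{gathered}
Q_s(G,F)=\nabla_v\cdot\big(A_s[G]\nabla_vF_s-a_s[G]F_s\big),\\
A_s[G]=\sum_{r=\pm}\frac{q_s^2q_r^2}{m_s^2}\,\Phi*G_r,\qquad
a_s[G]=\sum_{r=\pm}\frac{q_s^2q_r^2}{m_sm_r}\,(\nabla\cdot\Phi)*G_r .
\end{gathered}
\end{equation}
One has $Q(M,M)=0$ for the Maxwellians $M=M_{[n,u,\theta]}$ with $n=[n_+,n_-]$, given by
\[
M_s=n_s\Big(\frac{m_s}{2\pi\theta}\Big)^{3/2}e^{-\zeta_s},\qquad \zeta_s=\frac{m_s|c|^2}{2\theta},\qquad c=v-u .
\]

\subsection{Compressible ideal MHD limit of VML}
Define constants $\nu_\pm>0$ and $\kappa_\pm$ by
\[
\sum_sm_s\nu_s=\sum_sq_s\kappa_s=1,\qquad \sum_sq_s\nu_s=\sum_sm_s\kappa_s=0 .
\]
Let $\eps$, $\delta$, $\gamma$ and the resistivity $\delta^2/\eps$ tend to zero. Formally, collisions make $F$ a Maxwellian, Gauss's law gives $n_s=\nu_s\rho$, and the Lorentz force gives the ideal Ohm's law $E+u\times B=0$. The conservation laws then become the compressible ideal MHD equations for $U=(\rho,u,\theta,B)$:
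\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\partial_t\rho+\div(\rho u)=0,\\
&\rho(\partial_t+u\cdot\nabla)u+\nabla p=(\nabla\times B)\times B,\qquad p=(\nu_++\nu_-)\rho\theta,\\
&(\partial_t+u\cdot\nabla)\theta+\tfrac23\theta\div u=0,\\
&\partial_tB-\nabla\times(u\times B)=0,\qquad \div B=0 .
\end{aligned}\right.
\end{equation}
If $\gamma$ is kept fixed, the displacement current survives, as in the semi-relativistic MHD of \cite{Boris}. One finds
\begin{equation}\label{MHDg}
\left\{\begin{aligned}
&\partial_t\rho+\div(\rho u)=0,\qquad \rho(\partial_t+u\cdot\nabla)u+\nabla p-j\times B=0,\\
&(\partial_t+u\cdot\nabla)\theta+\tfrac23\theta\div u=0,\qquad \partial_tB+u\div B+\nabla\times E=0,
\end{aligned}\right.
\end{equation}
where $E=B\times u$ and the conduction current is
\begin{equation}\label{j}
j=\nabla\times B-\gamma^2(\partial_tE+u\div E).
\end{equation}
The term $u\div B$ vanishes for all our solutions. Following Godunov \cite{Godunov}, we keep it in order to symmetrize the system. This paper justifies both limits.

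\subsection{Hydrodynamic limits for collisional plasmas}
Ideal MHD is the basic macroscopic model of a magnetized plasma, and its formal derivation from \eqref{VML} is classical \cite{Braginskii,Freidberg}. In the mathematical literature, Jang and Masmoudi \cite{JM} obtained compressible MHD models from the two-species Vlasov-Maxwell-Boltzmann (VMB) system, assuming that the kinetic solutions exist and converge strongly. A related formal hierarchy is given in \cite{ADFL}. The rigorous results fall into two groups.

The first group concerns the diffusive scaling, in which the distribution is a vanishing fluctuation of a global Maxwellian and the limit is incompressible and viscous. Ars\'enio and Saint-Raymond \cite{ASR} studied renormalized solutions of VMB, and Jiang and Luo \cite{JLuo} studied classical ones. Zhang \cite{Zhang} reached incompressible MHD in this way. Lei and Jiang \cite{LJ} treated VML with Coulomb potential and obtained the incompressible Navier-Stokes-Fourier-Maxwell system.

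The second group concerns compressible limits and follows Caflisch's work \cite{Caflisch} on neutral gases; see also \cite{GJJ}, and \cite{DYY1,LLXZ} for small-amplitude flows with Landau collisions. For one species of charged particles, the Euler-Maxwell system was derived in \cite{GX,OWX} in the relativistic case. In the non-relativistic case it was derived for small amplitudes by Duan, Yang and Yu \cite{DYY2} from VMB, and by Lei, Liu, Xiao and Zhao \cite{LLXZ} from VML. Recently Wang, Xu, Yang and Zhong \cite{WXYZ} proved the convergence of the one-dimensional two-species VML system to a weak rarefaction wave, with fields that vanish in the limit.

In the plasma results of the second group, $\delta$ and $\gamma$ are fixed. The Lorentz force is then of order one and the electric field is controlled by the energy. Both properties are lost in the MHD limit. We know of no earlier proof that general smooth solutions of \eqref{MHD}, even small ones, are limits of solutions of VML or VMB.

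\subsection{Notations}
Pairs such as $f=[f_+,f_-]$, $m=[m_+,m_-]$ and $q=[q_+,q_-]$ are multiplied componentwise. We write $\la f,\psi\ra=\sum_s\int f_s\psi_s\,dv$. The symbol $\iint$ means integration in $(x,v)$ together with summation over $s$. We put $D=\partial_t+v\cdot\nabla_x$ and $\jv=(1+|v|^2)^{1/2}$. The derivatives $\partial^\alpha$ act on $x$ only, and $\|\cdot\|$ is the norm of $L^2(\T^3)$.

The collision invariants form the six-dimensional space
\[
\cN=\operatorname{span}\{[1,0],\ [0,1],\ mv_1,\ mv_2,\ mv_3,\ m|v|^2\}.
\]
Given a Maxwellian $M$, let $\bP$ be the orthogonal projection of $L^2(M\,dv)$ onto $\cN$, and let $\phi^\perp=\phi-\bP\phi$.

The Landau diffusion is measured by the following norm on vectors $y\in\R^3$:
\[
[y]^2=\jv^{-3}\big(|y|^2+|v\times y|^2\big).
\]
For $k\in\R$ we set
\begin{gather*}
|f|_k^2=\la\jv^{2k},f^2\ra,\qquad |f|_{\sigma,k}^2=\la\jv^{2k},f^2+[\nabla_vf]^2\ra,\\
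|S|_{*,k}=\sup\{\la S,\psi\ra:\ |\psi|_{\sigma,-k}\le1\}.
\end{gather*}
The $L^2_x$ norms of these quantities are $\|f\|_k$, $\|f\|_{\sigma,k}$ and $\|S\|_{*,k}$. Finally, $\chi_R(v)=\chi(|v|/R)$ is a smooth cutoff with values in $[0,1]$, equal to $1$ for $|v|\le R$ and to $0$ for $|v|\ge2R$.

\subsection{Main results}
For $z=(f,e,b)$, where $e$ and $b$ are vector fields on $\T^3$, let
\[
\|z\|_k=\|f\|_k+\|e\|+\|b\|,\qquad
\|z\|_{\cX_k}=\sup_{0\le t\le T}\|z\|_k+\Big(\int_0^T\|f\|_{\sigma,k}^2\,dt\Big)^{1/2}.
\]
Elements of $\cX_k$ are required to be continuous in time for $\|\cdot\|_k$. For integers $N\ge4$ and $\ell\ge6$ we put
\begin{equation}\label{norms}
k_\alpha=\ell+2(N-|\alpha|),\quad
\|z\|_{\cH^N_\ell}=\sum_{|\alpha|\le N}\|\partial^\alpha z\|_{k_\alpha},\quad
\|z\|_{\cX^N_\ell}=\sum_{|\alpha|\le N}\|\partial^\alpha z\|_{\cX_{k_\alpha}} .
\end{equation}
A solution of \eqref{VML} means an element of $\cX^N_\ell$ that satisfies the equations in the sense of distributions.

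Fix a solution $U^0=(\rho^0,u^0,\theta^0,B^0)\in C^\infty([0,T]\times\T^3)$ of \eqref{MHD} with $\rho^0,\theta^0>0$, and any number $K\ge2$. We call $(\eps,\delta,\gamma)\in(0,1]^3$ \emph{admissible} if
\begin{equation}\label{adm}
\delta\le K\eps,\qquad \eps^{1/4}+\frac{\eps^{3/2}}\delta\le K\gamma,
\end{equation}
and if, in case $B^0$ vanishes somewhere in $[0,T]\times\T^3$, also $\eps\le K\delta$.

Constants, including those implicit in $\lesssim$ and $O(\cdot)$, may depend on $U^0$, $T$, $K$, the masses, the charges and the orders of norms and expansions. Unless we say otherwise, they do not depend on the admissible triple. Since $\eps\le K^4\gamma^4$, all three parameters are small when $\gamma$ is small.

For small $\gamma$, Lemma \ref{lem:Ug} gives a smooth solution $U^\gamma$ of \eqref{MHDg} on $[0,T]$ with $U^\gamma(0)=U^0(0)$. For $\gamma\ge0$ we write
\[
Z^\gamma=\big(M_{[\nu\rho^\gamma,u^\gamma,\theta^\gamma]},\ B^\gamma\times u^\gamma,\ B^\gamma\big).
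\]
The first theorem gives existence on the whole interval $[0,T]$, with uniform bounds.

\begin{theorem}\label{thm1}
Let $N\ge4$ and $\ell\ge6$. There is $L_0$, depending only on $N$, $\ell$ and $m_+/m_-$, such that for each integer $L\ge L_0$ there are $\gamma_0,C>0$ with the following property. For every admissible triple with $\gamma\le\gamma_0$ there is a smooth profile $Z^a=(F^a,E^a,B^a)$ on $[0,T]$ such that:
\begin{itemize}
\item[(i)] Suppose that $Z^{in}=(F^{in},E^{in},B^{in})$ satisfies the last line of \eqref{VML} and
\begin{equation}\label{data}
F^{in}\ge0,\qquad \|Z^{in}-Z^a(0)\|_{\cH^N_\ell}\le\eps^{2L}.
\end{equation}
Then \eqref{VML} has exactly one solution $Z=(F,E,B)$ on $[0,T]$ with $Z(0)=Z^{in}$ and $\|Z-Z^a\|_{\cX^N_\ell}\le\eps^L$. It satisfies $F\ge0$ and
\begin{equation}\label{rate1}
\sup_{0\le t\le T}\|Z(t)-Z^\gamma(t)\|_{\cH^N_\ell}\le C\eps .
\end{equation}
\item[(ii)] There are smooth data as in {\rm(i)} for which $F^{in}$ is strictly positive and has Gaussian decay.
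\end{itemize}
\end{theorem}

The second theorem is the ideal MHD limit. Let $u[F]=\la F,mv\ra/\la F,m\ra$ be the bulk velocity.

\begin{theorem}\label{thm2}
The solutions in Theorem \ref{thm1} satisfy, for $0\le t\le T$,
\begin{gather}
\|Z-Z^0\|_{\cH^N_\ell}+\|J[F]-\nabla\times B^0\|_{H^N}+\|\varrho[F]\|_{H^N}\le C\gamma^2,\label{rate2}\\
\|E+u[F]\times B\|_{H^N}\le C\delta .\label{ohm}
\end{gather}
Hence, along any sequence of admissible triples with $\gamma\to0$, the MHD solution $U^0$ is the limit of nonnegative solutions of \eqref{VML}, uniformly on $[0,T]$.
\end{theorem}

\begin{remark}
We comment on the scope of these statements.
\begin{itemize}
\item No smallness of $U^0$ or $T$ is assumed, and the oscillation of the temperature is unrestricted.
\item The scaling $\delta=\eps^{b_1}$, $\gamma=\eps^{b_2}$ is always admissible for $b_1=1$ and $0<b_2\le\frac14$. If $B^0$ has no zeros, all $1\le b_1\le\frac32-b_2$ are allowed, so $\tau$ may tend to infinity.
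\item The parameter $\gamma$ may tend to zero arbitrarily slowly, or stay fixed. In the latter case \eqref{rate1} justifies \eqref{MHDg}. This describes a given plasma observed on larger and larger scales, for which $\tau$ and $\gamma$ are constant.
\item The data are prepared to high order, as in \cite{Caflisch}, and we do not treat initial layers. The weakly magnetized range $\delta\gg\eps$, which contains resistive MHD, is not covered. We do not claim that the exponents in \eqref{adm} are optimal.
\end{itemize}
\end{remark}

\subsection{Outline of proofs}
We construct an approximate solution and prove that it is stable. Write $(f,e,b)$ for the remainder. There are three difficulties.
\begin{itemize}
\item[i)] The operator $\delta^{-1}(E+v\times B)\cdot\nabla_v$ is at least as singular as the collision operator. Its coefficients are not small, depend on $x$ and grow in $v$, while the Coulomb dissipation degenerates for large $v$.
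\item[ii)] The collision operator is symmetric for the weight $1/M$, but $DM/M$ grows like $|v|^3$.
\item[iii)] The energy controls only $\gamma e$. The linearized Joule heating $\int\vartheta\,e\cdot j\,dx$, where $\vartheta$ is the temperature moment of $f$, would give a growth factor $e^{Ct/\gamma}$ if it were estimated directly.
\end{itemize}
We deal with them as follows.
\begin{itemize}
\item[1)] For i) we use the main idea of Lei and Jiang \cite{LJ}. No velocity derivative enters the energy. The weight is radial, so that it commutes with the gyration, and its order drops with each space derivative. A commutator with the Lorentz force is then controlled by the Landau diffusion and by a norm with fewer space derivatives. (Weights that depend on the number of derivatives go back to Guo \cite{Guo02,Guo12}.) In \cite{LJ} these commutators are absorbed by the smallness of $B$. We observe that the hierarchy is triangular, so that large and singular fields cost only a fixed power of $\eps$. An approximate solution of high order pays for this loss.
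\item[2)] For ii) we replace $1/M$ by $1/\omega$, where
\[
\omega=\theta^{-1}M+\eps^{\fm}(\eps^{-4}+|v|^2)^{-k}
\]
and $\fm$ depends on the mass ratio. The first term is radial about $u$. The second is radial about the origin and is so flat that it does not feel the field $E/\delta$. This single weight takes the place of the decompositions and coupled norms of \cite{Caflisch,GJJ,LLXZ,DL}.
\item[3)] For iii) we split $\vartheta$ at the frequency $1/\delta$. At low frequencies, the momentum equation of one species writes $e+u\times b$ as a time derivative plus harmless terms. At high frequencies, the equation for the heat flux shows that $\vartheta$ is damped. This second step is a localized version of the interactive functionals used in \cite{DS}.
\item[4)] The approximate solution is a Hilbert-type expansion in Braginskii's ordering \cite{Braginskii}, in which collisions and gyration are inverted together. Radial weights again make the inverse bounded uniformly in $\tau$.
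\end{itemize}

\subsection{The structure}
Section \ref{sec:app} constructs the approximate solution. Section \ref{sec:lin} proves a Lyapunov inequality for the linearized system, and Section \ref{sec:der} extends it to space derivatives. Section \ref{sec:non} closes the nonlinear estimates and proves Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{sec:lim}. The Appendix contains the facts on the collision operator that we use.

\section{The approximate solution}\label{sec:app}

\subsection{The fluid system}
For $y=(e,b)$ define
\begin{align*}
\mathcal M_uy&=\big(\gamma^2(\partial_te+u\div e)-\nabla\times b,\ \ \partial_tb+u\div b+\nabla\times e\big),\\
\Lambda_uy&=\big(e+u\times b,\ \ b-\gamma^2u\times e\big).
\end{align*}
The next lemma combines the balances of electromagnetic energy and momentum.

\begin{lemma}\label{lem:sym}
There are symmetric matrices $H_i(u,\gamma^2)$, $0\le i\le3$, such that
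\[
\Lambda_u\tilde y\cdot\mathcal M_uy=\tilde y\cdot\Big(H_0\partial_ty+\sum_{i=1}^3H_i\partial_{x_i}y\Big)\qquad\text{for all }\tilde y=(\tilde e,\tilde b).
\]
Their quadratic forms are
\begin{align*}
y\cdot H_0y&=\gamma^2|e|^2+|b|^2-2\gamma^2u\cdot(e\times b),\\
y\cdot H_iy&=2(e\times b)_i+\gamma^2\big(2(u\cdot e)e_i-|e|^2u_i\big)+2(u\cdot b)b_i-|b|^2u_i .
\end{align*}
\end{lemma}
\begin{proof}
Replace $(\partial_t,\nabla)$ by $(\xi_0,\xi)$. The left side becomes
\[
\xi_0\big(\gamma^2\tilde e\cdot e+\tilde b\cdot b\big)+(\xi-\gamma^2\xi_0u)\cdot(e\times\tilde b+\tilde e\times b)+\gamma^2\mathsf s(\tilde e,e)+\mathsf s(\tilde b,b),
\]
where $\mathsf s(\tilde b,b)=(u\cdot\tilde b)(\xi\cdot b)+(u\cdot b)(\xi\cdot\tilde b)-(u\cdot\xi)\,\tilde b\cdot b$. This is symmetric in $y$ and $\tilde y$.
\end{proof}

\begin{lemma}\label{lem:Ug}
System \eqref{MHDg} is symmetrizable hyperbolic where $\rho,\theta>0$ and $\gamma|u|<1$, with coefficients smooth in $(U,\gamma^2)$. For small $\gamma$, its solution $U^\gamma$ with $U^\gamma(0)=U^0(0)$ exists on $[0,T]$. Moreover $\div B^\gamma=0$, and $U^\gamma-U^0=O(\gamma^2)$ in $C^\infty([0,T]\times\T^3)$.
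\end{lemma}
\begin{proof}
Given $\tilde U=(\tilde\rho,\tilde u,\tilde\theta,\tilde b)$, set $\tilde e=B\times\tilde u+\tilde b\times u$. The map $\tilde U\mapsto\tilde y=(\tilde e,\tilde b)$ is the differential of $U\mapsto(E,B)$. Multiply the four equations by
\[
\frac p{\rho^2}\tilde\rho,\qquad \tilde u,\qquad \frac{3p}{2\theta^2}\tilde\theta,\qquad \tilde b-\gamma^2u\times\tilde e
\]
and add. The terms without fields give the usual symmetric form of the Euler equations. Since $(j\times B)\cdot\tilde u=j\cdot(\tilde e+u\times\tilde b)$, the other terms add up to $\Lambda_u\tilde y\cdot\mathcal M_u(E,B)$. By Lemma \ref{lem:sym} this is also symmetric, and the total coefficient of $\partial_t$ is positive definite.

Now apply the local theory of symmetric hyperbolic systems \cite[Chapter 2]{Majda}: a smooth solution continues as long as it is bounded in $C^1$ and stays in a compact subset of the state space. The function $U^0$ solves \eqref{MHDg} up to $O(\gamma^2)$. As long as $\|U^\gamma-U^0\|_{H^3}$ is below a small fixed number, the energy estimate for the difference gives $\|U^\gamma-U^0\|_{H^i}\le C_i\gamma^2$ for every $i\ge3$. For small $\gamma$ this holds on $[0,T]$ by continuity. Time derivatives are estimated from the equations. Finally, $\partial_t\div B+\div(u\div B)=0$.
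\end{proof}

\subsection{The expansion}
Given $(u,\theta)$, we pass to the variable $\xi=c/\sqrt\theta$ by writing $f(v)=\theta^{-3/2}\hat f(\xi)$. Then
\[
\widehat M=n\mu,\qquad \mu_s=\Big(\frac{m_s}{2\pi}\Big)^{3/2}e^{-m_s|\xi|^2/2},\qquad \widehat{Q(g,f)}=\theta^{-3/2}Q(\hat g,\hat f).
\]
Let $\cS$ be the Fr\'echet space of smooth pairs $g(\xi)$ such that $\mu_s^{-\lambda}\nabla^i_\xi g_s$ is bounded for all $i\geq 0$ and all $\lambda<1$. Let $\mathfrak S=C^\infty([0,T]\times\T^3;\cS)$. The operator $Q$ is continuous from $\cS\times\cS$ to $\cS$. In the variable $\xi$, the operator $D$ has coefficients polynomial in $\xi$, so it preserves $\mathfrak S$.

Let $\cN^*$ be the nine-dimensional space spanned by $\cN$ and the pairs $[\xi_i,0]$. Put
\[
X=\{g\in\cS:\ \la g,\psi\ra=0\ \text{for all }\psi\in\cN^*\},
\]
and let $\Pi_n$ be the projection of $\cS$ onto $X$ along $n\mu\cN^*$. Define
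\begin{equation}\label{Aop}
\begin{gathered}
L_ng=-Q(n\mu,g)-Q(g,n\mu),\qquad \Omega_Bg=\frac qm(\xi\times B)\cdot\nabla_\xi g,\\
\cA=\theta^{-3/2}\Pi_nL_n+\tau\Omega_B .
\end{gathered}
\end{equation}
The operator $\Omega_B$ preserves both $X$ and $n\mu\cN^*$. By Lemma \ref{lem:res}, $\cA$ is invertible on $X$.

\begin{proposition}\label{prop:app}
Let $I\ge1$ be an integer. For admissible triples with $\gamma$ small, there is a smooth $Z^a=(F^a,E^a,B^a)$ of the form
\[
F^a=M+\eps G,\qquad M=M_{[n,u,\theta]},\qquad E^a=B^a\times u+\delta Y,
\]
with the following properties.
\begin{itemize}
\item[(i)] $(n,u,\theta,B^a)=(\nu\rho^\gamma,u^\gamma,\theta^\gamma,B^\gamma)+O(\eps)$ and $Y=O(1)$ in $C^\infty$, and $\widehat G=O(1)$ in $\mathfrak S$.
\item[(ii)] With $j$ defined by \eqref{j} from $(u,E^a,B^a)$,
\begin{equation}\label{Gmom}
\int G_s\,dv=0,\qquad \eps\int cG_s\,dv=\delta\kappa_sj .
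\end{equation}
\item[(iii)] Amp\`ere's law and the two divergence equations in \eqref{VML} hold exactly. The errors
\begin{align*}
\cR&=DF^a+\frac q{\delta m}(E^a+v\times B^a)\cdot\nabla_vF^a-\frac1\eps Q(F^a,F^a),\\
\cR_B&=\partial_tB^a+\nabla\times E^a
\end{align*}
satisfy $\widehat\cR=O(\eps^I)$ in $\mathfrak S$, $\cR_B=O(\eps^I)$ in $C^\infty$, $\la\cR,q\ra=0$ and $\div\cR_B=0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the ansatz.} Freeze $\gamma$ and $\tau\ge1/K$, and regard $\delta=\eps/\tau$ as a function of $\eps$. The unknowns are $U=(\rho,u,\theta,B)$, a vector field $Y$, and a function $g(t,x)$ with values in $X$. Set $E=B\times u+\delta Y$, define $j$ by \eqref{j}, and put
\[
n_s=\nu_s\rho+\kappa_s\delta\gamma^2\div E,\qquad
h_s=\frac{\kappa_sm_s}{\sqrt\theta}(j\cdot\xi)\mu_s,\qquad \widehat G=g+\tau^{-1}h .
\]
Then \eqref{Gmom} holds. For $F^a=M+\eps G$ we get
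\[
\varrho[F^a]=\gamma^2\div E,\qquad J[F^a]=\varrho[F^a]u+j=\nabla\times B-\gamma^2\partial_tE .
\]
So the laws of Gauss and Amp\`ere hold for every choice of the unknowns. They imply $\la\cR,q\ra=\delta(\partial_t\varrho[F^a]+\div J[F^a])=0$.

Since $E+v\times B=\delta Y+c\times B$ and $(c\times B)\cdot\nabla_vM=0$, we have
\begin{equation}\label{Rhat}
\widehat\cR=(\theta^{-3/2}L_n+\tau\Omega_B)g+\Omega_Bh+\frac q{m\sqrt\theta}Y\cdot\nabla_\xi(n\mu)+W,
\end{equation}
where
\[
W=\widehat{DM}+\tau^{-1}\theta^{-3/2}L_nh+\eps\Big(DG+\frac qmY\cdot\nabla_vG-Q(G,G)\Big)^{\wedge}.
\]
The second and third terms in \eqref{Rhat} lie in $n\mu\cN^*$. Hence $\Pi_n\widehat\cR=\cA g+\Pi_nW$.

\emph{Step 2: the reduced system.} We want to solve
\begin{gather}
g+\cA^{-1}\Pi_nW=0,\label{ra}\\
-q_+n_+Y-q_+\kappa_+\,j\times B+\sqrt\theta\,\big\la\theta^{-3/2}L_ng+W,[m_+\xi,0]\big\ra=0,\label{rb}\\
\Big(\la\cR,m\ra,\ \la\cR,mc\ra,\ \frac{2\theta\la\cR,\zeta-\frac32\ra}{3(n_++n_-)},\ \partial_tB+u\div B+\nabla\times E\Big)=0 .\label{rc}
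\end{gather}
The left side of \eqref{rb} equals $\la\cR,[m_+c,0]\ra$. Together with $\la\cR,q\ra=0$, the left sides of \eqref{rb} and \eqref{rc} therefore determine all moments of $\widehat\cR$ against $\cN^*$.

The term $\tau\Omega_Bg$ belongs to $X$ and does not contribute to these moments. So $\tau$ enters \eqref{ra}--\eqref{rc} only through $\tau^{-1}\le K$ and through $\cA^{-1}$. For $U$ near $U^0$, the derivatives of $\cA^{-1}$ with respect to $(n,\theta,B)$ are bounded uniformly in $\tau$ by Lemma \ref{lem:res}. This is the only place where the condition on the zeros of $B^0$ is used.

At $\eps=0$ the system is triangular. Indeed, $n=\nu\rho$ and $E=B\times u$, so $j$, $h$ and $W$ depend on $U$ only. The collision terms have no moments against $\cN$. Neither has the term containing $Y$, because $\sum_sq_sn_s=0$. The term $\Omega_Bh$ contributes $-j\times B$ to the momentum, and nothing to the mass or the energy. The moments of $DM$ give the Euler operator. Thus \eqref{rc} at $\eps=0$ is exactly \eqref{MHDg}. Then \eqref{ra} gives $g$ in terms of $U$, and \eqref{rb} gives $Y$ in terms of $U$ and $g$.

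\emph{Step 3: solution to order $I$.} Insert $(U,g,Y)=\sum_{i=0}^I\eps^i(U_i,g_i,Y_i)$, with $U_0=U^\gamma$ and with $g_0,Y_0$ as just described. For $1\le i\le I$, set the coefficients of $\eps^i$ in \eqref{ra}--\eqref{rc} equal to zero. By Step 2, \eqref{rc} yields the linearization of \eqref{MHDg} at $U^\gamma$ for $U_i$, with a smooth source that depends only on coefficients of index less than $i$. This linear system is symmetrizable hyperbolic, and we solve it on $[0,T]$ with $U_i(0)=0$. Then \eqref{ra} and \eqref{rb} give $g_i$ and $Y_i$. All coefficients are bounded in $C^\infty$ or in $\mathfrak S$, uniformly in $\gamma$ and $\tau$.

The divergence of the last equation in \eqref{rc} gives inductively $\partial_t\div B_i+\div(u^\gamma\div B_i)=0$. Hence $\div B_i=0$, and so $\div B^a=0$ and $\div\cR_B=0$ for the resulting fields $(E^a,B^a)$.

By Taylor's formula in $\eps$, the left sides of \eqref{ra}--\eqref{rc} are $O(\eps^{I+1})$. Therefore $(1-\Pi_n)\widehat\cR=O(\eps^{I+1})$ and $\Pi_n\widehat\cR=O((1+\tau)\eps^{I+1})$. Since $\tau\le K\eps^{-1/2}$ by \eqref{adm}, the proof is complete.
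\end{proof}

\section{Lyapunov inequality for the linearized system}\label{sec:lin}

From now on $n,u,\theta,M,G,j$ refer to Proposition \ref{prop:app}, and $\gamma$ is small. We will use the following consequences of \eqref{adm}:
\begin{equation}\label{par}
\eps^{3/2}\lesssim\gamma\delta\le\delta\lesssim\eps,\qquad \gamma^{-2}\lesssim\eps^{-1/2}.
\end{equation}
Let $(\tilde E,\tilde B)$ be given fields with
\begin{equation}\label{tilde}
\sup_{0\le t\le T}\|(\tilde E-E^a,\tilde B-B^a)\|_{H^N}\le\delta ,
\end{equation}
and define
\begin{equation}\label{Top}
\cT=D+\frac q{\delta m}(\tilde E+v\times\tilde B)\cdot\nabla_v=D+\frac qm\Big(\tilde Y+\frac1\delta c\times\tilde B\Big)\cdot\nabla_v .
\end{equation}
Here $\tilde E$, $\tilde B$ and $\tilde Y=\delta^{-1}(\tilde E+u\times\tilde B)$ are uniformly bounded. We study the linear system
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\cT f+\frac q{\delta m}(e+v\times b)\cdot\nabla_vF^a=\frac1\eps\big(Q(F^a,f)+Q(f,F^a)\big)+S,\\
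&\gamma^2\partial_te-\nabla\times b=-J[f],\qquad \partial_tb+\nabla\times e=S_B
\end{aligned}\right.
\end{equation}
for $z=(f,e,b)$, with the constraints
\begin{equation}\label{con}
\gamma^2\div e=\varrho[f],\qquad \div b=0 .
\end{equation}
Lemma \ref{lem:Q} gives $A_s[F^a]y\cdot y\sim[y]^2$ and $|a_s[F^a]\cdot y|\lesssim[y]$ for small $\eps$. Hence, for every $k\ge0$,
\begin{equation}\label{gard}
\la Q(F^a,f),\jv^{2k}f\ra\le-c_0|f|_{\sigma,k}^2+C|f|_k^2 ,\qquad c_0>0 .
\end{equation}
In the rest of this section $k\ge6$ is fixed.

\begin{lemma}\label{lem:wp}
Suppose that $\|z(0)\|_k$ and $\int_0^T(\|S\|_{*,k}^2+\|S_B\|^2)\,dt$ are finite. Then \eqref{lin} has a unique solution $z\in\cX_k$. The energy identity obtained by multiplying the first equation by $wf$ is valid for every smooth weight $w$ with $w\sim\jv^{2k}$ and $|\cT w|+[\nabla_vw]\le Cw$. If $\la S,q\ra=0$ and $\div S_B=0$, then \eqref{con} is propagated. In this lemma the constants may depend on $(\eps,\delta,\gamma)$.
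\end{lemma}

\begin{proof}
We follow the variational method used in \cite{Degond}. For smooth $z$ with compact support in $v$, pair \eqref{lin} with $(\jv^{2k}f,e,b)$. The term $(v\times\tilde B)\cdot\nabla_v$ gives zero. By \eqref{gard} and \eqref{QfH}, the collision terms control $\|f\|_{\sigma,k}^2$ up to $C\|f\|_k^2$. The other terms without time derivative or source are bounded by $C\|z\|_k^2$. After conjugation by $e^{-Ct}$, Lemma \ref{lem:Lions} applies, with test functions that vanish at $t=T$ and whose norm includes the trace at $t=0$. It gives a weak solution with $\int_0^T(\|f\|_{\sigma,k}^2+\|e\|^2+\|b\|^2)\,dt<\infty$.

For any such solution, $(e,b)$ solves Maxwell's equations with sources in $L^2$. So it is continuous in $L^2$ and satisfies the energy identities. Moreover $\chi_Rf\in L^2_{t,x}H^1_v$ and $D(\chi_Rf)\in L^2_{t,x}H^{-1}_v$. Mollification in $x$ commutes with $D$. Therefore $\chi_Rf$ is continuous in $L^2$, and the equation may be multiplied by $\chi_R^2wf$. Since $(v\times\tilde B)\cdot\nabla_v\chi_R=0$ and $|\nabla_v\chi_R|\lesssim1/R$, we can let $R\to\infty$. The same identity with $\chi_R-\chi_{R'}$ in place of $\chi_R$ shows that $\chi_Rf$ converges in $\|\cdot\|_k$ uniformly in time. Thus $z\in\cX_k$, and uniqueness follows from Gronwall's lemma. The constraints follow from $\partial_t\varrho[f]+\div J[f]=\delta^{-1}\la S,q\ra$.
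\end{proof}

\subsection{The weight}
Let $\fm=8\max\{m_+/m_-,m_-/m_+\}$, and put
\[
\eta=\eps^{\fm}(\eps^{-4}+|v|^2)^{-k},\qquad \omega_s=\theta^{-1}M_s+\eta .
\]
These functions satisfy
\begin{gather}
\eps^{4k+\fm}\jv^{-2k}\le\eta\le\eps^{\fm}\jv^{-2k},\qquad |\nabla_v\eta|+|\nabla_v^2\eta|\lesssim\eps^2\eta,\label{w1}\\
[\nabla_v\omega_s]\lesssim\omega_s,\qquad M_r\eta\lesssim\eps^8\omega_s,\qquad |\cT\omega|\lesssim\jv^3M+\eta .\label{w2}
\end{gather}
The bounds \eqref{w1} are immediate. The first bound in \eqref{w2} holds because $v\times c=u\times v$, so that $[c]\lesssim1$. For the second, let $\varsigma=8/\fm$. Then $M_r\lesssim M_s^\varsigma$, and so $M_r\eta\lesssim\eta^\varsigma M_s^\varsigma\eta^{1-\varsigma}\lesssim\eps^8\omega_s$. For the third, apply the second form of \eqref{Top} to $M/\theta$ and the first form to $\eta$. In each case the magnetic term vanishes, and $\delta^{-1}|\tilde E\cdot\nabla_v\eta|\lesssim\eps^2\delta^{-1}\eta\lesssim\eta$.

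Let $z\in\cX_k$ solve \eqref{lin} and \eqref{con}. Write $f=\omega\phi$ and $\bar e=e+u\times b$. The energy, dissipation and source functionals are
\begin{align*}
\cE&=\iint\omega\phi^2+\gamma^2\|e\|^2+\|b\|^2,\\
\cD&=\iint M\big([\nabla_v\phi^\perp]^2+\jv^{-1}|\phi^\perp|^2\big)+\iint\eta[\nabla_v\phi]^2,\\
\cG&=\eps^{-4k-\fm}\|S\|_{*,k}^2+\|S_B\|^2 .
\end{align*}
Since $\bP\phi$ lies in a finite-dimensional space, \eqref{w1} and \eqref{w2} give
\begin{gather}
\|f\|_k+\gamma\|\bar e\|+\eps^{-4}\|\eta\phi\|_k\lesssim\cE^{1/2},\qquad \cE\lesssim\eps^{-4k-\fm}\|z\|_k^2,\label{n1}\\
\|f\|_{\sigma,k}^2+\eps^{4k+\fm}\|\phi\|_{\sigma,-k}^2\lesssim\iint\omega\big(\phi^2+[\nabla_v\phi]^2\big)\lesssim\cE+\cD .\label{n2}
\end{gather}
We write the macroscopic part of $\phi$ as
\[
(\bP\phi)_s=\mathsf a_s+m_s\mathsf u\cdot c+\vartheta_0\,\frac{m_s|c|^2}2,
\]
and define the temperature moment
\[
\vartheta=\la f,\psi^{(0)}\ra,\qquad \psi^{(0)}=\frac{2(\zeta-\frac32)}{3(n_++n_-)} .
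\]
The averages of $\zeta_s$, $\zeta_s^2$, $\zeta_s^3$ against $M_s/n_s$ are $\frac32$, $\frac{15}4$, $\frac{105}8$. Hence $\vartheta=\vartheta_0+\la\eta\phi,\psi^{(0)}\ra$, and
\begin{equation}\label{th0}
\|\vartheta-\vartheta_0\|\lesssim\eps^4\cE^{1/2}.
\end{equation}

\subsection{The basic energy estimate}

\begin{lemma}\label{lem:en}
Let $\cE_0=\cE-2\gamma^2\int u\cdot(e\times b)\,dx$. Then $\cE_0\sim\cE$, and for some $c_1>0$,
\begin{equation}\label{en}
\frac12\frac d{dt}\cE_0+\frac{c_1}\eps\cD\le\int\vartheta\,\bar e\cdot j\,dx+C(\cE+\cG).
\end{equation}
\end{lemma}

\begin{proof}
The equivalence holds because $\gamma$ is small. We multiply the kinetic equation by $\phi$, which is allowed by Lemma \ref{lem:wp} with $w=1/\omega$.

\emph{Transport.} We have
\[
\iint\phi\,\cT f=\frac12\frac d{dt}\iint\omega\phi^2+\frac12\iint\phi^2\,\cT\omega .
\]
Where $\jv\ge\eps^{-1/8}$, Gaussian decay and \eqref{w1} give $\jv^3M\lesssim\eta$. Elsewhere $\jv^3\le\eps^{-1/2}\jv^{-1}$; there we split $\phi=\bP\phi+\phi^\perp$ and use this bound on $\phi^\perp$. By \eqref{w2},
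\begin{equation}\label{e1}
\iint\phi^2|\cT\omega|\lesssim\cE+\eps^{-1/2}\cD .
\end{equation}

\emph{Collisions.} Insert $f=\theta^{-1}M\phi+\eta\phi$. With the form $\cB_M$ of Lemma \ref{lem:coer}, an integration by parts gives
\begin{align*}
-\la Q(M,f)+Q(f,M),\phi\ra={}&\theta^{-1}\cB_M(\phi,\phi)+\la\eta,A[M]\nabla_v\phi\cdot\nabla_v\phi\ra\\
&-\tfrac12\la Q(M,[\eta,\eta]),\phi^2\ra-\la Q(\eta\phi,M),\phi\ra .
\end{align*}
After integration in $x$, the first line on the right is $\gtrsim\cD$, by Lemmas \ref{lem:Q} and \ref{lem:coer}. The functions $A_s[M]$, $\nabla_vA_s[M]$ and $a_s[M]$ are bounded, and $|\nabla_v\cdot a_s[M]|\lesssim M_++M_-$. So \eqref{w1} and \eqref{w2} give $|Q_s(M,[\eta,\eta])|\lesssim\eps^2\omega_s$. The last term is estimated by \eqref{QfH}, \eqref{n1} and \eqref{n2}. The second line therefore contributes $O(\eps^2(\cE+\cD))$.

For the part $\eps G$ of $F^a$, Lemma \ref{lem:Q} and the bound $[\nabla_v\omega]\lesssim\omega$ give
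\[
|\la Q(G,f)+Q(f,G),\phi\ra|\lesssim\la\omega,\phi^2+[\nabla_v\phi]^2\ra .
\]
Altogether, for some $c_2>0$,
\begin{equation}\label{e2}
-\frac1\eps\iint\big(Q(F^a,f)+Q(f,F^a)\big)\phi\ge\frac{c_2}\eps\cD-C(\cE+\cD).
\end{equation}

\emph{The fields acting on $M$.} Note that $e+v\times b=\bar e+c\times b$ and $\nabla_vM=-mcM/\theta$. Since $\theta^{-1}M\phi=f-\eta\phi$,
\begin{equation}\label{e3}
\iint\frac q{\delta m}(\bar e+c\times b)\cdot\nabla_vM\,\phi=-\int\bar e\cdot\big(J[f]-\varrho[f]u\big)dx+O\Big(\frac{\eps^4}{\gamma\delta}\cE\Big).
\end{equation}
The error is $O(\cE)$ by \eqref{par}. By \eqref{con}, Maxwell's equations read $\mathcal M_u(e,b)=(\varrho[f]u-J[f],S_B)$. Multiply them by $\Lambda_u(e,b)$ and use Lemma \ref{lem:sym}. The only term of the quadratic forms that is not bounded by $C(\gamma^2|e|^2+|b|^2)$ is $2(e\times b)_i$, and it has constant coefficients. Hence
\begin{equation}\label{e4}
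\frac12\frac d{dt}\int(e,b)\cdot H_0(e,b)\,dx+\int\bar e\cdot\big(J[f]-\varrho[f]u\big)dx\lesssim\cE+\|S_B\|^2 .
\end{equation}
The singular integrals in \eqref{e3} and \eqref{e4} cancel.

\emph{The fields acting on $\eps G$.} After an integration by parts, this term equals
\[
-\frac\eps\delta\iint\frac qmG\,(\bar e+c\times b)\cdot\nabla_v\phi .
\]
We have $\nabla_v\bP\phi=m(\mathsf u+\vartheta_0c)$ and $(c\times b)\cdot c=0$. By \eqref{Gmom} and $|G_s|\lesssim M_s^{3/4}$, the term is
\[
-\int\big(\vartheta_0\,\bar e\cdot j+(j\times b)\cdot\mathsf u\big)dx+O\Big(\frac\eps{\gamma\delta}(\cE\cD)^{1/2}\Big).
\]
By \eqref{par} and \eqref{th0}, this equals
\begin{equation}\label{e5}
-\int\vartheta\,\bar e\cdot j\,dx+O\big(\cE+\eps^{-1/2}(\cE\cD)^{1/2}\big).
\end{equation}

Finally, $|\iint S\phi|\lesssim\cG+\cE+\cD$ by \eqref{n2}. Add \eqref{e1}--\eqref{e5} and use Young's inequality. For small $\eps$, the errors containing $\cD$ are absorbed by $c_2\cD/\eps$, and \eqref{en} follows.
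\end{proof}

\subsection{The Joule heating term}

\begin{lemma}\label{lem:int}
There is an interactive functional $\cE^{int}(t)$ with $|\cE^{int}|\lesssim\eps^{1/2}\cE$ such that
\begin{equation}\label{int}
\int\vartheta\,\bar e\cdot j\,dx+\frac d{dt}\cE^{int}\lesssim\cE+\cG+\eps^{-1/2}\big((\cE\cD)^{1/2}+\cD\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: moment equations.} Let $\psi$ be a pair of polynomials in $c$ of degree at most three, with coefficients bounded in $C^1_{t,x}$. Since $k\ge6$, moments of $f$ of degree at most four are bounded by $|f|_k$. Testing \eqref{lin} with $\delta\psi$ gives
\begin{equation}\label{mom}
\delta\partial_t\la f,\psi\ra+\delta\div\la f,v\psi\ra-\bar e\cdot\Big\la\frac qmM,\nabla_v\psi\Big\ra=\mathsf r_\psi,
\end{equation}
where
\begin{equation}\label{rpsi}
\begin{aligned}
\mathsf r_\psi={}&\delta\la f,\cT\psi\ra+\frac\delta\eps\la Q(F^a,f)+Q(f,F^a),\psi\ra\\
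&+\eps\Big\la\frac qmG,(\bar e+c\times b)\cdot\nabla_v\psi\Big\ra+\delta\la S,\psi\ra .
\end{aligned}
\end{equation}
For $H=M$ or $H=G$ we have
\begin{equation}\label{Qpsi}
|\la Q(H,f),\psi\ra|+|\la Q(f,H),\psi\ra|\lesssim|f|_k .
\end{equation}
For the first term, move both derivatives off $f$. For the second, use \eqref{QfH}. Put $\mathsf H=\cE^{1/2}+\|S\|_{*,k}$. Since $\delta\lesssim\eps\lesssim\gamma$, we get $\|\mathsf r_\psi\|\lesssim\mathsf H$.

Besides $\psi^{(0)}$, we use the vector-valued test functions
\[
\psi^{(1)}=\Big[\frac{m_+c}{q_+n_+},\,0\Big],\qquad
\psi^{(2)}=\Big[\frac{2m_+}{5n_+\theta}\Big(\zeta_+-\frac52\Big)c,\,0\Big],
\]
and we set $\mathsf m=\la f,\psi^{(1)}\ra$ and $\mathsf q=\la f,\psi^{(2)}\ra$. The coefficient $\la\frac qmM,\nabla_v\psi\ra$ is zero for $\psi^{(0)}$ and $\psi^{(2)}$, and it is the identity matrix for $\psi^{(1)}$. With $O(\cdot)$ measured in $L^2_x$, we obtain
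\begin{equation}\label{m01}
\delta\partial_t\vartheta=\delta\div O(\mathsf H)+O(\mathsf H),\qquad
\bar e=\delta\partial_t\mathsf m+\delta\div O(\mathsf H)+O(\mathsf H).
\end{equation}

For the heat flux $\mathsf q$ we need more. Let $\mathsf N=\cD^{1/2}+\eps^4\cE^{1/2}$. Moments of degree at most four of
\[
f-\theta^{-1}M\bP\phi=\theta^{-1}M\phi^\perp+\eta\phi
\]
are $O(\mathsf N)$. The Gaussian averages listed before \eqref{th0} give
\[
\la\theta^{-1}M\bP\phi,\psi^{(2)}\ra=0,\qquad \la\theta^{-1}M\bP\phi,\psi^{(2)}\otimes v\ra=\vartheta_0\,\mathrm{Id}.
\]
Therefore
\begin{equation}\label{m2}
\delta\partial_t\mathsf q+\delta\nabla\vartheta+\delta\div\mathsf p=\mathsf r,\qquad \|\mathsf q\|+\|\mathsf p\|\lesssim\mathsf N,
\end{equation}
with $\mathsf r=\mathsf r_{\psi^{(2)}}$. We examine the terms of \eqref{rpsi} for this choice.
\begin{itemize}
\item The first is $\frac{q_+}{m_+}\mathsf q\times\tilde B+O(\delta\cE^{1/2})$.
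\item By \eqref{Qpsi}, the second is $-\frac\delta{\eps\theta}\cB_M(\phi^\perp,\psi^{(2)})+O((\eps^4+\delta)\cE^{1/2})$.
\item The third is $O(\eps\gamma^{-1}\cE^{1/2})$.
\end{itemize}
By \eqref{par} we conclude that
\begin{equation}\label{r2}
\|\mathsf r\|\lesssim\cD^{1/2}+\gamma\cE^{1/2}+\|S\|_{*,k}.
\end{equation}

\emph{Step 2: low frequencies.} Let $\Theta=(1-\delta^2\Delta)^{-1}$. The operators $\Theta$, $\delta\nabla\Theta$ and $\delta^2\nabla^2\Theta$ are uniformly bounded on $L^2$. By \eqref{m01},
\begin{equation}\label{dth}
\|\Theta(\delta\partial_t\vartheta)\|+\|\delta\nabla\Theta(\delta\partial_t\vartheta)\|\lesssim\mathsf H .
\end{equation}
Insert the formula for $\bar e$ from \eqref{m01}, and integrate by parts in $t$ and $x$. Since $j$ is bounded in $C^1$,
\begin{equation}\label{low}
\int(\Theta\vartheta)\,\bar e\cdot j\,dx=\frac d{dt}I_1+O(\mathsf H^2),\qquad I_1=\delta\int(\Theta\vartheta)\,\mathsf m\cdot j\,dx .
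\end{equation}
Here and below the product rule in time is justified by mollification in $x$: the moments lie in $L^2_tL^2_x$, their time derivatives lie in $L^2_tH^{-1}_x$, and the multipliers gain a derivative.

\emph{Step 3: high frequencies.} Let
\[
\mathsf K=\int\vartheta\,(1-\Theta)\vartheta\,dx=\delta^2\int\nabla\vartheta\cdot\nabla\Theta\vartheta\,dx .
\]
By Plancherel's theorem, $\|(1-\Theta)\vartheta\|^2\le\mathsf K$ and $\|\delta\nabla\Theta\vartheta\|^2\le\mathsf K$. In particular,
\begin{equation}\label{high}
\Big|\int\big((1-\Theta)\vartheta\big)\,\bar e\cdot j\,dx\Big|\le\frac{\mathsf K}{2\gamma^2}+C\cE .
\end{equation}
Test \eqref{m2} with $\delta\nabla\Theta\vartheta$. With $I_2=\delta\int\mathsf q\cdot\delta\nabla\Theta\vartheta\,dx$, this gives
\[
\mathsf K+\frac d{dt}I_2=\int\Big(\mathsf q\cdot\delta\nabla\Theta(\delta\partial_t\vartheta)+\mathsf p:\delta^2\nabla^2\Theta\vartheta+\mathsf r\cdot\delta\nabla\Theta\vartheta\Big)dx .
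\]
By \eqref{dth}, the right side is at most $C\mathsf N\mathsf H+\frac12\mathsf K+\frac12\|\mathsf r\|^2$. So \eqref{r2} yields
\begin{equation}\label{K}
\frac12\mathsf K+\frac d{dt}I_2\lesssim(\cE\cD)^{1/2}+\cD+\gamma^2\cE+\|S\|_{*,k}^2 .
\end{equation}
Divide \eqref{K} by $\gamma^2$, recall that $\gamma^{-2}\lesssim\eps^{-1/2}$, and combine the result with \eqref{low} and \eqref{high}. We obtain \eqref{int} with $\cE^{int}=\gamma^{-2}I_2-I_1$. Finally, $|\cE^{int}|\lesssim\delta\gamma^{-2}\cE\lesssim\eps^{1/2}\cE$.
\end{proof}

\begin{proposition}\label{prop:lin}
Let $P_k=2k+\fm/2+1$. For small $\gamma$, every solution $z\in\cX_k$ of \eqref{lin} and \eqref{con} satisfies
\begin{equation}\label{linest}
\|z\|_{\cX_k}\lesssim\eps^{-P_k}\Big\{\|z(0)\|_k+\Big(\int_0^T\big(\|S\|_{*,k}^2+\|S_B\|^2\big)dt\Big)^{1/2}\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
The functional $\widetilde\cE=\cE_0+2\cE^{int}$ is equivalent to $\cE$. Lemmas \ref{lem:en} and \ref{lem:int}, with Young's inequality, give
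\[
\frac d{dt}\widetilde\cE+\frac{c_1}\eps\cD\le C(\widetilde\cE+\cG),
\]
where $C$ does not depend on $(\eps,\delta,\gamma)$. Apply Gronwall's lemma, and then use \eqref{n1}, \eqref{n2} and $\|e\|\le\gamma^{-1}\cE^{1/2}$.
\end{proof}

The exponent $P_k$ does not depend on the order $I$ of the approximate solution. Only the constants and the required smallness of $\gamma$ do.

\section{The weighted estimates on space derivatives}\label{sec:der}

We now use the hierarchy of weights \eqref{norms}, modeled on \cite{LJ}. For vectors $e,b,y$ one has $|(e+v\times b)\cdot y|\le(|e|+|b|)\jv^{3/2}[y]$. An integration by parts in $v$ therefore gives
\begin{equation}\label{lor}
|(e+v\times b)\cdot\nabla_vf|_{*,k}\le(|e|+|b|)\,|f|_{k+2}.
\end{equation}
The loss of two powers of $\jv$ is exactly the gain in $k_\alpha$ when one space derivative is removed.

\begin{proposition}\label{prop:der}
Let $P=(N+1)(P_{\ell+2N}+2)$, and let $\gamma$ be small. Assume \eqref{tilde}, $\la S,q\ra=0$, $\div S_B=0$, and \eqref{con} at $t=0$. Then the solution of \eqref{lin} satisfies
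\[
\|z\|_{\cX^N_\ell}\lesssim\eps^{-P}\mathcal Y,\qquad
\mathcal Y=\|z(0)\|_{\cH^N_\ell}+\sum_{|\alpha|\le N}\Big(\int_0^T\big(\|\partial^\alpha S\|_{*,k_\alpha}^2+\|\partial^\alpha S_B\|^2\big)dt\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
We use induction on $|\alpha|$. The function $\partial^\alpha z$ solves \eqref{lin} and \eqref{con} with sources $\partial^\alpha S+\mathcal C_\alpha$ and $\partial^\alpha S_B$. Here $\mathcal C_\alpha$ is a linear combination, over $0\ne\beta\le\alpha$, of the terms
\begin{gather*}
\frac q{\delta m}(\partial^\beta\tilde E+v\times\partial^\beta\tilde B)\cdot\nabla_v\partial^{\alpha-\beta}f,\qquad
\frac q{\delta m}(\partial^{\alpha-\beta}e+v\times\partial^{\alpha-\beta}b)\cdot\nabla_v\partial^\beta F^a,\\
\frac1\eps Q(\partial^\beta F^a,\partial^{\alpha-\beta}f),\qquad \frac1\eps Q(\partial^{\alpha-\beta}f,\partial^\beta F^a).
\end{gather*}
For the first term use \eqref{lor}. If $|\beta|\le N-2$, take the fields in $L^\infty_x$. Otherwise $|\beta|\ge3$, and we take the fields in $L^2_x$ and $\partial^{\alpha-\beta}f$ in $L^\infty_x$. By $H^2\subset L^\infty$, at most $|\alpha|-1$ derivatives fall on $f$ in either case, so the weight $k_\alpha+2$ is available. The other three terms are handled by \eqref{tri} and the smoothness and rapid decay of $F^a$. Since $\delta^{-1}\lesssim\eps^{-3/2}$,
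\[
\Big(\int_0^T\|\mathcal C_\alpha\|_{*,k_\alpha}^2dt\Big)^{1/2}\lesssim\eps^{-3/2}\sum_{|\beta|<|\alpha|}\|\partial^\beta z\|_{\cX_{k_\beta}} .
\]
Proposition \ref{prop:lin} with $k=k_\alpha$ now gives
\[
\|\partial^\alpha z\|_{\cX_{k_\alpha}}\lesssim\eps^{-P_{\ell+2N}-2}\Big(\mathcal Y+\sum_{|\beta|<|\alpha|}\|\partial^\beta z\|_{\cX_{k_\beta}}\Big),
\]
and the estimate follows after $N+1$ steps.

To justify the differentiation, replace the last derivative by a difference quotient. The quotient belongs to $\cX_{k_\alpha}$ by the induction hypothesis, and the same bounds hold uniformly in the increment. Its weak limit solves the differentiated system, and it belongs to $\cX_{k_\alpha}$ by the proof of Lemma \ref{lem:wp}.
\end{proof}

\section{The nonlinear estimates}\label{sec:non}

In this section we prove Theorem \ref{thm1}. Let $L_0=P+2$ and $L\ge L_0$, and take $Z^a$ from Proposition \ref{prop:app} with $I=2L$.

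\emph{Step 1: existence and uniqueness.} The function $Z=Z^a+z$ solves \eqref{VML} if and only if $z=(f,e,b)$ solves \eqref{lin} and \eqref{con} with
\begin{equation}\label{subs}
(\tilde E,\tilde B)=(E^a+e,B^a+b),\qquad S=\frac1\eps Q(f,f)-\cR,\qquad S_B=-\cR_B .
\end{equation}
Let $\mathbb B$ be the closed ball of radius $\eps^L$ in $\cX^N_\ell$. For $z\in\mathbb B$, let $\Psi(z)$ be the solution of \eqref{lin} with coefficients and sources \eqref{subs} and initial value $Z^{in}-Z^a(0)$. Condition \eqref{tilde} holds because $\eps^L\ll\delta$. Also $\la S,q\ra=0$ and $\div S_B=0$, and the initial value satisfies \eqref{con}.

Distribute derivatives as in the proof of Proposition \ref{prop:der} and use \eqref{tri}. This gives
\[
\|\partial^\alpha Q(f,f)\|_{*,k_\alpha}\lesssim\|z\|_{\cH^N_\ell}\sum_{|\beta|\le|\alpha|}\|\partial^\beta f\|_{\sigma,k_\beta}.
\]
By Proposition \ref{prop:der},
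\[
\|\Psi(z)\|_{\cX^N_\ell}\lesssim\eps^{-P}(\eps^{2L}+\eps^{2L-1})\lesssim\eps^{L+1}.
\]
So $\Psi$ maps $\mathbb B$ into itself when $\gamma$ is small.

Let $z,z'\in\mathbb B$, and let $f''$ be the kinetic component of $\Psi(z')$. The difference $\Psi(z)-\Psi(z')$ solves \eqref{lin} and \eqref{con} with the coefficients given by $z$, zero initial value, $S_B=0$ and
\[
S=\frac1\eps\big(Q(f-f',f)+Q(f',f-f')\big)-\frac q{\delta m}\big(e-e'+v\times(b-b')\big)\cdot\nabla_vf'' .
\]
Take the differences in $L^2_x$ and the other factors in $L^\infty_x$. This is possible because $k_\alpha\ge\ell+2$ for $|\alpha|\le2$. By \eqref{tri}, \eqref{lor} and Proposition \ref{prop:lin},
\[
\|\Psi(z)-\Psi(z')\|_{\cX_\ell}\le C\eps^{L-P_\ell-3/2}\|z-z'\|_{\cX_\ell}\le\tfrac12\|z-z'\|_{\cX_\ell}.
\]
The iterates $\Psi^i(0)$ thus converge in $\cX_\ell$ to a solution $z$ of the nonlinear problem. By lower semicontinuity, $\|z\|_{\cX^N_\ell}\le\eps^L$. Proposition \ref{prop:der} and the uniqueness in Lemma \ref{lem:wp}, applied with \eqref{subs}, show that the derivatives of $z$ are continuous in time. So $z$ is the unique fixed point of $\Psi$ in $\mathbb B$. Estimate \eqref{rate1} follows from Proposition \ref{prop:app}(i).

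\emph{Step 2: positivity.} With the fields \eqref{subs}, we have $\cT F=\eps^{-1}Q(F,F)$. Multiply by $\underline F=\min(F,0)$, using radial cutoffs and mollification in $x$ as in Lemma \ref{lem:wp}. Since $\sup_x|f|_4\lesssim\eps^L$, \eqref{gard} and \eqref{tri} give
\[
\frac\eps2\frac d{dt}\|\underline F\|_0^2=\iint Q(F^a+f,\underline F)\,\underline F\le-(c_0-C\eps^L)\|\underline F\|_{\sigma,0}^2+C\|\underline F\|_0^2 .
\]
As $\underline F(0)=0$, Gronwall's lemma gives $F\ge0$. This proves (i).

\emph{Step 3: positive data.} The profile $F^a(0)$ may be negative for large $v$, so we modify it there. Let $R^2=\Lambda|\log\eps|$. At $t=0$ put $(E^{in},B^{in})=(E^a,B^a)$ and
\[
F^{in}_s=\Big(1+\frac\eps{n_s}\int(1-\chi_R)G_s\,dv\Big)M_s+\eps\chi_RG_s .
\]
By \eqref{Gmom}, $\int F^{in}_s\,dv=n_s$, so the divergence constraints hold. The functions $\partial^\alpha G$ have uniform Gaussian decay. For a large fixed $\Lambda$ we therefore have $\|Z^{in}-Z^a(0)\|_{\cH^N_\ell}\le\eps^{2L}$.

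On the support of $\chi_R$ we have $M_s\ge\eps^{C\Lambda}$. By the definition of $\cS$, for every $\lambda<1$,
\[
\eps\chi_R|G_s|\le C_\lambda\eps\chi_RM_s^\lambda\le C_\lambda\eps^{1-C\Lambda(1-\lambda)}M_s .
\]
Choose $\lambda$ with $C\Lambda(1-\lambda)\le\frac12$. Then $F^{in}_s\ge\frac12M_s$ for small $\eps$. This proves (ii) and completes the proof of Theorem \ref{thm1}. \qed

\section{Limit to the compressible ideal MHD equations}\label{sec:lim}

We prove Theorem \ref{thm2}. Lemma \ref{lem:Ug} gives $\|Z^\gamma-Z^0\|_{\cH^N_\ell}\lesssim\gamma^2$. Since $\eps\lesssim\gamma^4$, \eqref{rate1} implies $\|Z-Z^0\|_{\cH^N_\ell}\lesssim\gamma^2$.

The charge and the current contain the factor $1/\delta$, so for them we use the finer bound on $z=Z-Z^a$. It gives
\[
\|\varrho[f]\|_{H^N}+\|J[f]\|_{H^N}\lesssim\delta^{-1}\eps^L\lesssim\eps .
\]
By Proposition \ref{prop:app} and Lemma \ref{lem:Ug}, in every Sobolev norm,
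\[
\varrho[F^a]=\gamma^2\div E^a=O(\gamma^2),\qquad J[F^a]=\nabla\times B^a-\gamma^2\partial_tE^a=\nabla\times B^0+O(\gamma^2).
\]
This proves \eqref{rate2}.

Finally, \eqref{Gmom} and $\sum_sm_s\kappa_s=0$ show that $u[F^a]=u$. Thus $E^a+u[F^a]\times B^a=\delta Y$. Since $H^N$ is an algebra and the mass density is bounded below,
\[
\|E+u[F]\times B\|_{H^N}\lesssim\delta+\eps^L\lesssim\delta .
\]
This is \eqref{ohm}. \qed

\appendix
\section{Appendix}

Here $M=M_{[n,u,\theta]}$, and the constants are uniform for $(n,u,\theta)$ in a compact set on which $n_\pm,\theta>0$. We quote two facts from Degond and Lemou \cite{DLe} and Guo \cite{Guo02}. If $M_0$ is the standard Maxwellian of one species, then
\begin{gather}
(\Phi*M_0)y\cdot y\sim[y]^2,\label{G1}\\
\int\!\!\int M_0M_{0*}\,\Phi(v-v_*)(\nabla\phi-\nabla\phi_*)\cdot(\nabla\phi-\nabla\phi_*)\,dv\,dv_*\gtrsim\int M_0\big([\nabla\phi]^2+\jv^{-1}\phi^2\big)dv,\label{G2}
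\end{gather}
the latter for $\phi$ orthogonal to $1,v,|v|^2$ in $L^2(M_0\,dv)$. The star denotes evaluation at $v_*$. A bounded translation or dilation of $v$ changes $[\,\cdot\,]$ into an equivalent norm. So both facts hold with $M_s$ in place of $M_0$.

\begin{lemma}\label{lem:Q}
{\rm(i)} One has $|A_s[g]y\cdot y'|\lesssim|g|_4[y][y']$ and $A_s[M]y\cdot y\sim[y]^2$. If $g$ is bounded by a Gaussian, then $|a_s[g]|\lesssim\jv^{-2}$.

{\rm(ii)} For $k\ge0$,
\begin{equation}\label{tri}
|Q(g,f)|_{*,k}\lesssim|g|_4\,|f|_{\sigma,k}.
\end{equation}

{\rm(iii)} If $|H_s|+|\nabla_vH_s|\lesssim M_s^{3/4}$, then
\begin{equation}\label{QfH}
|\la Q(f,H),\psi\ra|\lesssim|f|_4\,\la M,[\nabla_v\psi]^2\ra^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
With $w=v-v_*$, we have $\Phi(w)y\cdot y'=|w|^{-3}(w\times y)\cdot(w\times y')$ and $\nabla\cdot\Phi=-2w/|w|^3$. In particular, $\nabla_v\cdot a_s[g]$ is a linear combination of $g_+$ and $g_-$.

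On $|w|\ge\jv/2$, use $|w\times y|\lesssim\la v_*\ra\jv^{3/2}[y]$ and $\int\la v_*\ra^2|g|\,dv_*\lesssim|g|_4$. On $|w|<\jv/2$ we have $\la v_*\ra\ge\jv/2$, so the integral of $|w|^{-1}|g|$ over this set is $\lesssim\jv^{-7/2}|g|_4$. Since $|y|\le\jv^{3/2}[y]$, this proves the bound on $A_s[g]$. The statement on $A_s[M]$ is \eqref{G1}.

The same splitting and the Hardy-Littlewood-Sobolev inequality give $a_s[g]=a'+a''$ with
\begin{equation}\label{asplit}
\|\jv^2a'\|_{L^\infty_v}+\|\jv^4a''\|_{L^6_v}\lesssim|g|_4 .
\end{equation}
If $g$ is bounded by a Gaussian, so is $a''$. This proves (i).

Now $\la Q(g,f),\psi\ra=-\sum_s\int(A_s[g]\nabla f_s-a_s[g]f_s)\cdot\nabla\psi_s\,dv$. In (ii), the terms with $A_s$ and $a'$ are bounded by the Cauchy-Schwarz inequality. For $a''$, use H\"older's inequality with exponents $(6,3,2)$ and
\[
\|\jv^{k-3/2}f\|_{L^3_v}\lesssim\|\jv^{k-3/2}f\|_{H^1_v}\lesssim|f|_{\sigma,k}.
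\]
Part (iii) follows from the same formula, (i) and \eqref{asplit}.
\end{proof}

The next lemma passes from one species to two by the argument of \cite{DJMZ,GZ}.

\begin{lemma}\label{lem:coer}
The form $\cB_M(\phi,\psi)=-\la Q(M,M\phi)+Q(M\phi,M),\psi\ra$ is symmetric, vanishes if $\phi\in\cN$, and satisfies
\[
\cB_M(\phi,\phi)\sim\la M,[\nabla_v\phi^\perp]^2+\jv^{-1}|\phi^\perp|^2\ra .
\]
\end{lemma}

\begin{proof}
Since $\Phi(w)w=0$, we have $a_s[M]=-A_s[M]\nabla_v\zeta_s$. Symmetrization then gives
\[
\cB_M(\phi,\psi)=\frac12\sum_{s,r}q_s^2q_r^2\int\!\!\int M_sM_{r*}\,\Phi(v-v_*)\,d_{sr}\phi\cdot d_{sr}\psi\,dv\,dv_*,
\]
where $d_{sr}\phi=m_s^{-1}\nabla\phi_s(v)-m_r^{-1}\nabla\phi_r(v_*)$. The symmetry, the vanishing on $\cN$ and the upper bound follow from this formula and \eqref{G1}.

For the lower bound, write $\phi=\phi'+\phi''$, where $\phi_s'$ is the projection of $\phi_s$ onto $\operatorname{span}\{1,v,|v|^2\}$ in $L^2(M_s\,dv)$. By \eqref{G2}, the terms with $r=s$ control $\la M,[\nabla_v\phi'']^2+\jv^{-1}|\phi''|^2\ra$. Hence
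\[
\cB_M(\phi',\phi')\le2\cB_M(\phi,\phi)+2\cB_M(\phi'',\phi'')\lesssim\cB_M(\phi,\phi).
\]
Write $\phi_s'=\mathsf a_s+m_s\mathsf u_s\cdot c+\frac12\vartheta_sm_s|c|^2$. If $\cB_M(\phi',\phi')=0$, then $\mathsf u_+-\mathsf u_-+\vartheta_+c-\vartheta_-c_*$ is parallel to $c-c_*$ for all $c\ne c_*$. This forces $\mathsf u_+=\mathsf u_-$ and $\vartheta_+=\vartheta_-$, that is, $\phi'\in\cN$. As $\phi'$ ranges over a ten-dimensional space, $\cB_M(\phi',\phi')$ controls the squared distance from $\phi'$ to $\cN$. The constant is uniform by compactness of the parameter set.
\end{proof}

We use the following form of the Lax-Milgram theorem, due to J.-L. Lions.

\begin{lemma}[{\cite[Chapter III]{Lions}}]\label{lem:Lions}
Let $\mathcal V$ be a pre-Hilbert space continuously embedded in a Hilbert space $\mathcal W$. Let $\mathfrak a$ be a bilinear form on $\mathcal W\times\mathcal V$ which is continuous in its first argument and satisfies $\mathfrak a(\psi,\psi)\ge c_0\|\psi\|_{\mathcal V}^2$. Then for each $l\in\mathcal V'$ there is $\phi\in\mathcal W$ with $\mathfrak a(\phi,\cdot)=l$ and $\|\phi\|_{\mathcal W}\le Cc_0^{-1}\|l\|_{\mathcal V'}$, where $C$ is the norm of the embedding.
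\end{lemma}

\begin{lemma}\label{lem:res}
For $n_\pm,\theta,\tau>0$ and $B\in\R^3$, the operator $\cA$ of \eqref{Aop} is a bijection of $X$, and $\cA^{-1}$ depends smoothly on $(n,\theta,B)$. Let $(n,\theta,B)$ range over a compact set. Assume either that $\tau$ is bounded, or that $B\ne0$ on this set. Then $\cA^{-1}$ and each of its derivatives in $(n,\theta,B)$ are continuous on $X$, uniformly in $(n,\theta,B,\tau)$.
\end{lemma}

\begin{proof}
We work in the variable $\xi$, so that $M=n\mu$ and $\zeta_s=m_s|\xi|^2/2$. In Steps 1 and 2, ``bounded'' means bounded by a seminorm of $S$ in $\cS$, with a constant independent of $\tau$ and $B$.

\emph{Step 1: a weak solution.} If $g=M\phi\in X$, then $\bP\phi=0$ and $\la\cA g,\phi\ra=\theta^{-3/2}\cB_M(\phi,\phi)$. By Lemma \ref{lem:coer}, $\cA$ is injective. Give $X$ the norm $\la M,[\nabla\phi]^2+\la\xi\ra^{-1}\phi^2\ra^{1/2}$. For $S\in X$, Lemma \ref{lem:Lions} provides a weak solution $g$ of $\cA g=S$ in the completion of $X$, with bounded norm.

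The moments of $\Omega_Bg$ and $S$ against $\cN^*$ vanish. So the equation holds in the sense of distributions, where $(1-\Pi_n)L_ng$ is a bounded element of $M\cN^*$. For $y=\mu_s^{-1/2}g_s$ it reads
\begin{equation}\label{ell}
-\nabla\cdot(A\nabla y)+Vy+\theta^{3/2}\tau\,\Omega_By=\Xi,
\end{equation}
with $A=A_s[M]$ and
\begin{gather*}
V=\tfrac14A\nabla\zeta_s\cdot\nabla\zeta_s-\tfrac12\nabla\cdot(A\nabla\zeta_s),\\
\Xi=\mu_s^{-1/2}\big(\theta^{3/2}S+(1-\Pi_n)L_ng+Q(g,M)\big)_s .
\end{gather*}
The coefficients $A$ and $V$ are smooth, and their derivatives grow at most polynomially. For large $\xi$, $A\nabla\zeta_s\cdot\nabla\zeta_s\sim\la\xi\ra^{-1}$, while $\nabla\cdot(A\nabla\zeta_s)=-\nabla\cdot a_s[M]$ has Gaussian decay. The function $Q_s(g,M)$ is a sum of terms of the form $M_s$ times a polynomial times one of $g_r$, $\Phi*g_r$, $(\nabla\cdot\Phi)*g_r$. By Lemma \ref{lem:Q}(i) and \eqref{asplit}, $e^{\lambda\zeta_s}\nabla^i\Xi$ is therefore bounded in $L^2$ for every $\lambda<\frac12$, once $|\nabla^{i'}g|_4$ is bounded for all $i'\le i$.

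\emph{Step 2: decay and regularity.} We use Agmon's weights \cite{Agmon}. Let $0<\lambda<\frac12$ and $w=\chi_Re^{\lambda\min(\zeta_s,R')}$, and multiply \eqref{ell} by $w^2y$. Since $w$ is radial, the term with $\tau$ disappears:
\[
\int A\nabla(wy)\cdot\nabla(wy)+\int(Vw^2-A\nabla w\cdot\nabla w)y^2=\int\Xi\,w^2y .
\]
Let $R\to\infty$. Outside a ball that depends only on $\lambda$ and the compact set, $V-\lambda^2A\nabla\zeta_s\cdot\nabla\zeta_s\gtrsim\la\xi\ra^{-1}$. Inside this ball, $y$ is bounded in $L^2$ by Step 1. Now let $R'\to\infty$. Powers of $\la\xi\ra$ can be absorbed by decreasing $\lambda$. We find that $e^{\lambda\zeta_s}y$ and $e^{\lambda\zeta_s}\nabla y$ are bounded in $L^2$ for all $\lambda<\frac12$.

Suppose that the same is known, for both species, for all derivatives of order at most $i$, where $i\ge1$. Then $y\in H^{i+2}_{loc}$ by elliptic regularity. Apply the full tensor $\nabla^i$ to \eqref{ell} and contract with $\chi_R^2e^{2\lambda\zeta_s}\nabla^iy$. Since $\Omega_B$ generates rotations,
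\[
\nabla^i(\Omega_By):\nabla^iy=\tfrac12\Omega_B|\nabla^iy|^2,
\]
so the term with $\tau$ disappears again. After one integration by parts, every term other than the principal one contains at most one factor $\nabla^{i+1}y$. By the Cauchy-Schwarz inequality and the induction hypothesis with a larger $\lambda$, the function $e^{\lambda\zeta_s}\la\xi\ra^{-3/2}\nabla^{i+1}y$ is bounded in $L^2$. This completes the induction. By Sobolev embedding, $g\in X$, and $\cA^{-1}$ is continuous uniformly in $\tau$ and $B$.

\emph{Step 3: dependence on the parameters.} The resolvent identity shows that $\cA^{-1}$ is smooth in $(n,\theta,B)$, with $\partial\cA^{-1}=-\cA^{-1}(\partial\cA)\cA^{-1}$. If $\tau$ is bounded, this gives the uniform bounds.

If $B\ne0$, choose locally a smooth map $B\mapsto O(B)\in SO(3)$ with $B=|B|\,O(B)e_3$, where $e_3=(0,0,1)$. The rotations $g\mapsto g(O\,\cdot)$ act smoothly on $X$ and commute with $\Pi_nL_n$. They conjugate $\cA$ to
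\[
|B|\,\cA',\qquad \cA'=|B|^{-1}\theta^{-3/2}\Pi_nL_n+\tau\Omega_{e_3}.
\]
The inverse of $\cA'$ is bounded uniformly in $\tau$ by Step 2, and the derivatives of $\cA'$ in $(n,\theta,|B|)$ do not contain $\tau$. The resolvent identity again gives bounds uniform in $\tau$.
\end{proof}

\end{document}
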